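\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\SBim}{\mathrm{SBim}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\Kh}{\mathrm{Kh}}
\newcommand{\HH}{\mathcal{H}}

\begin{document}

\title[Skein lasagna modules of Stein domains]{On the nonvanishing of Khovanov skein lasagna modules of Stein domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Morrison, Walker and Wedrich extended Khovanov homology to an invariant of smooth 4-manifolds, the skein lasagna module. Ren and Willis later showed that this invariant detects exotic smooth structures, but also that it often vanishes. We prove that it is nonzero for every Stein domain, and that Rasmussen's invariant satisfies an adjunction inequality in every Stein domain. The proof uses an annular filtration to carry a transverse class from one framing of a cable to the next.
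\end{abstract}

\maketitle

\section{Introduction}

Since Rasmussen's proof of the Milnor conjecture \cite{Ra}, Khovanov homology has offered a combinatorial route to results that once required gauge theory. Contact geometry entered early. Plamenevskaya \cite{Pl} and Shumakovitch \cite{Sh} used braid representatives of transverse links to recover the slice-Bennequin inequality in the 4-ball.

Much less is known in other 4-manifolds. Morrison, Walker and Wedrich \cite{MWW} associate to an oriented 4-manifold $X$ a \emph{skein lasagna module} $\mathcal S_0^2(X)$. Manolescu and Neithalath \cite{MN} express it, for 2-handlebodies, through the Khovanov homology of cables. Ren and Willis \cite{RW}, whose orientation conventions we follow, proved that $\mathcal S_0^2(X;\Q)$ vanishes if $X$ contains a sphere of positive square. They also proved that it is nonzero for connected sums of $\overline{\mathbb{CP}}{}^2$ and for certain negatively framed handlebodies, and used it to distinguish an exotic pair. Likewise, Rasmussen's invariant satisfies an adjunction inequality in connected sums of $\overline{\mathbb{CP}}{}^2$ \cite{MMSW,Ren}.

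In Floer theory, results of this kind extend to all Stein domains, because contact invariants force the relevant cobordism maps to be nonzero. See \cite{HR} for adjunction inequalities and \cite{Zhu} for Floer lasagna modules. To our knowledge, it has been open whether the same is true in Khovanov homology, and even whether $\mathcal S_0^2(X;\Q)$ can be nonzero when $b_2^+(X)>0$. Our main theorems answer both questions.

\begin{theorem}\label{thm:lasagna}
Let $X$ be a Stein domain of real dimension four. Then the class of the empty filling in $\mathcal S_0^2(X;\Q)$ is nonzero.
\end{theorem}

This applies, for instance, to the trace of $+1$-surgery on $T(2,5)$, which is positive definite.

\begin{theorem}\label{thm:adj}
Let $X$ be a Stein domain, let $B\subset\operatorname{int}X$ be a 4-ball, and let $J$ be a knot in $S^3=\partial B$. If $J$ bounds a connected, oriented, smooth surface $S$ of genus $g$ in $X-\operatorname{int}B$, then
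\[
s(J)\ \geq\ [S]^2+|\langle c_1(X),[S]\rangle|-2g,
\]
where $s$ is Rasmussen's invariant over $\Q$.
\end{theorem}

\begin{corollary}\label{cor:adj}
A closed, connected, oriented surface $S$ in a Stein domain $X$ with $[S]^2>0$ satisfies $2g(S)-2\geq[S]^2+|\langle c_1(X),[S]\rangle|$.
\end{corollary}

\begin{remark}
Corollary \ref{cor:adj} is a known consequence of Seiberg--Witten theory \cite{LM}. What is new is that its proof here uses neither gauge theory nor Floer homology.
\end{remark}

Both theorems follow from a statement about cables. Let $K_1\cup\dots\cup K_m$ be a Legendrian link in $(S^3,\xi_{std})$, and let $X$ be the Stein domain obtained by attaching 2-handles with framings $tb(K_a)-1$. Let $L$ consist of $p_a$ copies of $K_a$ and $q_a$ reversed copies, parallel in these framings and taken in any order. Set
\[
N_a=p_a+q_a,\qquad \alpha_a=p_a-q_a,\qquad \alpha=(\alpha_a)\in H_2(X).
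\]

\begin{theorem}\label{thm:cable}
The graded Lee homology of $L$ contains a class of bidegree
\[
\Big(0,\ \alpha^2+|\langle c_1(X),\alpha\rangle|+\sum_a N_a\Big)
\]
whose component along the canonical generator of the given orientation is nonzero.
\end{theorem}

The obvious approach is to apply the Bennequin inequality to $L$. This produces a class whose degree lacks the term $\sum N_a$, up to an error depending only on $\alpha$. The loss is fatal, since a surface may run over the 2-handles arbitrarily often. No better transverse representative can repair it: when $\alpha=0$, the link $L$ bounds a union of annuli, so its self-linking numbers are at most zero.

Our approach instead resembles the method by which Baldwin, Vela-Vick and V\'ertesi identified the transverse invariants in knot Floer homology \cite{BVV}. They braid the transverse link and filter its complex using an auxiliary axis. They then recognize the transverse class as the generator of a rank one piece at the bottom of the filtration, so that equivalences must preserve it and never have to be computed.

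Here the transverse class lives on the cable $L^+$ with the contact framing. It is related to $L$ by a map $\mu$ that undoes a full twist. We characterize $\mu$ as the generator of a rank one group, and this forces it to commute with the exchange of strands. We then filter by the annulus in which the cable lies. On antisymmetric classes, the failure of $\mu$ to be an isomorphism is confined to the bottom two levels of the annular complex, and there Lee homology shows that it vanishes. An antisymmetrization of the transverse class therefore lifts from $L^+$ to $L$.

All of this takes place in the deformation of link homology introduced by Batson and Seed \cite{BS} and developed by Gorsky and Hogancamp \cite{GH}, who also constructed $\mu$. Our statement about antisymmetric classes is modeled on the fact, central to Haiman's work \cite{Ha}, that the ideal of the big diagonal in $(\mathbb C^2)^N$ contains every antisymmetric polynomial. It is akin to the Serre duality of \cite{GHMN}. The induction on diagonal strata in Section \ref{sec:annular} is also in the spirit of \cite{Ha}.

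\subsection*{Organization}
Section \ref{sec:prelim} provides background on Soergel bimodules, annular traces and deformed Khovanov homology. In Section \ref{sec:mu}, we define $\mu$ and the operators which exchange strands. In Section \ref{sec:levels}, we bound the annular complex of the full twist. Section \ref{sec:annular} shows that the cone of $\mu$ has no antisymmetric part, and Section \ref{sec:cables} deduces Theorem \ref{thm:cable}. The remaining results are proved in Section \ref{sec:stein}.

\section{Preliminaries}\label{sec:prelim}

We work over $\Q$. Complexes carry a homological grading $h$ and a quantum grading $q$, and differentials have bidegree $(h,q)=(1,0)$. The shift $\{k\}$ raises $q$ by $k$. We call $q-h$ the \emph{level}.

\subsection{Soergel Bimodules}
Let $R=\Q[x_1,\dots,x_N]$, with each $x_i$ of bidegree $(0,-2)$. Let $\SBim_N$ be the category of Soergel bimodules for $S_N$, with self-dual indecomposables $B_z$. We write $B_i$ for $B_{s_i}$, juxtaposition for the tensor product over $R$, and $\boxtimes$ for the external product. The standard maps $R\to B_i\to R$ each have $q$-degree $-1$, and their composite is $x_i-x_{i+1}$. Set
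\[
E_i=\big[R\to B_i\{1\}\big],\qquad F_i=\big[B_i\{-1\}\to R\big],
\]
with $R$ in degree $h=0$. The \emph{Rouquier complex} of a braid word is obtained by sending $\sigma_i$ to $E_i$ and $\sigma_i^{-1}$ to $F_i$. For $w\in S_N$ of length $l$, let $E_w$ and $F_w$ be the products of the $E_i$ and of the $F_i$ along a reduced word. We use the following facts.

\begin{enumerate}
\item[(S1)] Rouquier complexes are invertible, and words for the same braid give homotopy equivalent complexes \cite{Ro}. The morphism complex between two such words therefore has homology $R$, concentrated in $h=0$.
\item[(S2)] The homology of $\Hom(F_w,E_w)$ is free of rank one over $R$, on a generator of bidegree $(2l,2l)$ \cite{LW}.
\item[(S3)] $F_w$ is homotopy equivalent to a complex whose term in degree $h$ is a direct sum of bimodules $B_z\{h\}$ \cite{EW}.
\item[(S4)] Let $c$ be the Rouquier complex of a bundle of $N$ strands crossing over or under another bundle. There are homotopy equivalences $c\,(W\boxtimes R)\simeq(R\boxtimes W)\,c$ which are, up to homotopy, natural in $W\in\SBim_N$ and compatible with tensor products. The same holds for the other bundle \cite{LMRSW,SW}.
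\end{enumerate}

\subsection{The Variables $y$}
We recall the $y$-ification of \cite{GH}. Label each strand of a braid by a variable $y$ of bidegree $(2,2)$. These variables have level zero. At a crossing of strands labeled $y$ and $y'$, add to the differential of $E_i$ or $F_i$ the standard map in the reverse direction, multiplied by $\pm(y-y')$. The resulting differential squares to the \emph{curvature} $\sum\pm y\,x$, summed over the endpoints of the strands. Along each strand, the actions of $x$ at the two ends are homotopic.

Morphisms between two such objects with equal curvature form an honest complex, filtered by degree in the $y$'s. Suppose its homology at $y=0$ is concentrated in a single degree $h$. Then the associated spectral sequence collapses. Thus the homology is obtained by tensoring with $\Q[y]$, and every closed morphism of degree $h$ at $y=0$ lifts. In particular, the homotopy equivalences in (S1) lift. From now on Rouquier complexes are $y$-ified, unless we specify that $y=0$.

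The \emph{crossing change} $F_i\to E_i$ is the identity on $B_i$ and multiplication by $\pm(y-y')$ on $R$. It has bidegree $(2,2)$. Canceling the two copies of $B_i$ shows that its cone is equivalent to
\begin{equation}\label{eq:cone}
R\ \rightleftarrows\ R,
\end{equation}
with copies in levels $0$ and $1$, and with maps $\pm(x_i-x_{i+1})$ and $\pm(y-y')$. The crossing change is therefore an equivalence once $y-y'$ is inverted.

\subsection{The Annular Trace}
Let $\mathcal P_N$ be the category of finitely generated graded projective modules over $R\rtimes S_N$. Its indecomposables are the shifts of the modules $P_\lambda$ induced from the irreducible representations $\lambda$ of $S_N$. Closing up in an annulus gives a functor $\Tr\colon\SBim_N\to\mathcal P_N$, with natural isomorphisms $\Tr(VW)\cong\Tr(WV)$ and the following properties.

\begin{enumerate}
\item[(A1)] $\Tr$ identifies $\mathcal P_N$ with the Karoubi envelope of the graded horizontal trace of $\SBim_N$. It sends $R$ to the free module, with endomorphism ring $R\rtimes S_N$, and it sends $\boxtimes$ to the induction product. The bimodule $B_i$ goes to the sum of two shifts of the image of $(1-s_i)/2$. The graded multiplicity of $P_\lambda$ in $\Tr(V)$ is the corresponding Hecke character of $[V]$ \cite{EL,QRS,GW,GHW}.
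\item[(A2)] Let $G$ be an additive graded functor from $\SBim_N$ to graded modules. Suppose it has isomorphisms $G(VW)\cong G(WV)$ which are natural in $V$ and $W$ and multiplicative in $W$. Then $G$ factors through $\Tr$, compatibly with these isomorphisms \cite{BPW}. We also write $G$ for the induced functor on $\mathcal P_N$.
\item[(A3)] At $y=0$, the complex $\Tr(F_1\cdots F_{n-1})$ is homotopy equivalent to one with a single term $P_{(n-k,1^k)}$ in bidegree $(-k,-2k)$ for each $0\leq k<n$ \cite{GW}.
\end{enumerate}

The functor $\Tr$ annihilates the curvature of a pure braid, so it turns the Rouquier complex of a pure braid into an honest complex.

For a complex $Y$ in $\mathcal P_N$, put $Y_\lambda=\Hom_{S_N}(\lambda,Y/(x)Y)$, where $(x)=(x_1,\dots,x_N)$. If $Y$ is bounded below, then Gaussian elimination makes it homotopy equivalent to a \emph{minimal} complex. The differential of a minimal complex has entries in $(x)$, and its summands $P_\lambda$ are indexed by a basis of $H_*(Y_\lambda)$.

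\subsection{Deformed Khovanov Homology}
We use Bar-Natan's construction \cite{BN} with the Frobenius algebra $\Q[u][\mathsf X]/(\mathsf X^2-u^2)$, where $u$ has bidegree $(0,-2)$ and the elements $1,\mathsf X$ have $q$-degrees $1,-1$. Everything is defined over $\Q[u^2]$. There is a monoidal functor $\mathcal E$ from Soergel bimodules to Bar-Natan's category \cite{El,Vaz,BHPW}. It sends $B_i$ to the turnback $e_i$, the standard maps to saddles up to sign, and $x_i$ to $(-1)^i$ times a dot on the $i$th strand. In particular, $x_i+x_{i+1}$ acts by zero on $\mathcal E(B_i)$. Since $e_1e_2e_1=e_1$, we also have $\mathcal E(B_{s_1s_2s_1})=0$.

Let $D$ be a checkerboard shaded link diagram, with one variable $y$ for each component. Normalize the complex of each crossing so that both resolutions have level zero. As in \cite{BS}, add the backward saddle multiplied by $\pm(y-y')$. The sign is chosen so that the curvature is $\sum\pm y\mathsf X$, with signs alternating around the crossing according to the shading. The curvatures cancel in $D$, and we write $\HH(D)$ for the homology. It is finite dimensional in each bidegree, even after inverting $u$. For closed braids, it is computed by applying $\mathcal E$ to the Rouquier complex and closing up in the plane.

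Given an orientation $o$, the usual overall shift produces gradings $(h_o,q_o)$ with
\begin{equation}\label{eq:writhe}
q_o-h_o=\text{level}+\operatorname{writhe}(D,o).
\end{equation}
With these gradings, $\HH$ is invariant under Reidemeister moves. Indeed, every move of type II or III is a braid relation after rotating the picture, and at a kink the added term is zero. Setting $y=0$ in the complex gives \emph{graded Lee homology}, and setting $u=0$ as well gives $\Kh$.

\begin{lemma}\label{lem:lee}
There is a splitting $u^{-1}\HH(D)=\bigoplus_o M_o$ into simultaneous eigenspaces for the dots, indexed by orientations. Each $M_o$ is free of rank one over $\Q[u^{\pm1},y]$, on a generator with $h_o=0$.

In a closed braid, consider a crossing change between two distinct components. On $M_o$, it is an isomorphism if the two strands are antiparallel for $o$. It is $y-y'$ times an isomorphism if they are parallel.
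\end{lemma}

\begin{proof}
Choose a point on each component. The idempotents $(1\pm\mathsf X/u)/2$ at these points split the complex. By Lee's theorem \cite{Lee}, the homology of each summand at $y=0$ has rank one and lies in degree $h_o=0$ for the corresponding orientation $o$. The spectral sequence for the $y$-degree therefore collapses.

For the second statement, split further using the four ends of the crossing. Only summands whose eigenvalues agree along the strands have nonzero homology. If the strands are antiparallel, then $x_i$ and $x_{i+1}$ have opposite eigenvalues, so \eqref{eq:cone} is contractible. If they are parallel, then $x_i+x_{i+1}$ is invertible, so the turnback terms vanish. Both crossings then reduce to $R$, and the map is $\pm(y-y')$.
\end{proof}

The next lemma supplies our transverse class. It is the argument of \cite{Pl,Sh}, with the variables $y$ included.

\begin{lemma}\label{lem:benn}
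Suppose $(D,o)$ represents a Legendrian link with total Thurston--Bennequin number $tb$ and total rotation number $r$. Then $\HH(D)$ contains a class with $(h_o,q_o)=(0,tb+|r|)$ whose image in $u^{-1}\HH(D)$ generates $M_o$.
\end{lemma}

\begin{proof}
By Bennequin's theorem \cite{Be}, the transverse pushoff is the closure of an $n$-braid whose writhe $w$ satisfies $w-n=tb-r$. In this diagram, label the circles of the oriented resolution alternately by $\mathsf X+u$ and $\mathsf X-u$, as in \cite{Lee}. Every saddle leaving this resolution, forward or backward, multiplies two different labels and so gives zero. We obtain a cycle of bidegree $(0,w-n)$. It generates $M_o$ because it does so at $y=0$. Reidemeister moves preserve the eigenspaces, so it gives a class for $D$ with $q_o=tb-r$.

Reversing the orientation and applying the symmetry $u\mapsto-u$ gives such a class with $q_o=tb+r$.
\end{proof}

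\section{The Untwisting Map}\label{sec:mu}

In this section, we define the map $\mu$ and show that it commutes with the exchange of strands, first in the annulus and then in a cable.

\subsection{A Rank One Characterization}
Let $w_0\in S_N$ be the longest element. Then $\Omega=\Omega_N=F_{w_0}F_{w_0}$ is the Rouquier complex of the negative full twist. Changing every crossing in the second factor defines a map of level zero,
\[
\mu\colon\Omega\longrightarrow F_{w_0}E_{w_0}\simeq R.
\]
It changes exactly one crossing between each pair of strands. Let $C=C_N$ be its cone.

Now divide the strands into consecutive blocks of sizes $n_1,\dots,n_k$. Put $\Omega'=\Omega_{n_1}\boxtimes\dots\boxtimes\Omega_{n_k}$, and let $\mu'\colon\Omega'\to R$ be the product of the untwisting maps of the blocks. Write $w_0=v'v$, where $v$ is the longest element of $S_{n_1}\times\dots\times S_{n_k}$. Changing the crossings of $F_{v'}$ defines
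\[
\nu\colon\Omega\simeq F_vF_{v'^{-1}}F_{v'}F_v\longrightarrow F_vF_{v'^{-1}}E_{v'}F_v\simeq\Omega'.
\]
This map is an equivalence once $y_i-y_j$ is inverted for all $i,j$ in different blocks.

\begin{lemma}\label{lem:rankone}
In their respective bidegrees, the spaces of homotopy classes of maps $\Omega\to R$ and $\Omega\to\Omega'$ are one dimensional, spanned by $\mu$ and $\nu$. Moreover, $\mu'\nu$ is a nonzero multiple of $\mu$.
\end{lemma}

\begin{proof}
By invertibility, the two morphism complexes are equivalent to $\Hom(F_w,E_w)$ for $w=w_0$ and $w=v'$. By (S2), they have one dimensional homology in the stated bidegrees. The maps $\mu$, $\nu$ and $\mu'\nu$ are nonzero, since they become equivalences when all $y_i-y_j$ are inverted.
\end{proof}

\subsection{Exchanging Strands in the Annulus}
For an object $Z$ with the curvature of a pure braid, let $s_iZ$ denote $Z$ with $y_i$ and $y_{i+1}$ interchanged. Put $Z^{(i)}=E_i\,(s_iZ)\,F_i$. When $Z$ is $R$ or $\Omega$, there is an equivalence $\theta_i\colon Z\to Z^{(i)}$, unique up to a scalar. The composite
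\begin{equation}\label{eq:g}
g_i\colon\Tr(Z)\xrightarrow{\ \theta_i\ }\Tr\big(E_i(s_iZ)F_i\big)\cong\Tr\big(F_iE_i(s_iZ)\big)\simeq\Tr(s_iZ)
\end{equation}
is a self-equivalence of $\Tr(Z)$ which interchanges the actions of $y_i$ and $y_{i+1}$.

When $Z=R$, the differential vanishes, and for degree reasons $g_i$ is given by an element of $\Q[S_N]$. Since $g_i$ conjugates each $x_j$ to $x_{s_i(j)}$, this element is a multiple of $s_i$. We scale $\theta_i$ so that it equals $s_i$.

By Lemma \ref{lem:rankone}, we can then scale $\theta_i$ on $\Omega$ so that $\mu^{(i)}\theta_i\simeq\theta_i\mu$. A choice of homotopy gives an equivalence $\theta_i\colon C\to C^{(i)}$, and hence an operator $g_i$ on $\Tr(C)$ by \eqref{eq:g}. If $i$ and $i+1$ lie in the same block, then $\theta_i$ is defined on $\Omega'$ through that block. By Lemma \ref{lem:rankone}, the map $\nu$ commutes with $\theta_i$ up to a scalar. This scalar is $1$, because $\mu'$ and $\mu'\nu$ commute with $\theta_i$.

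We will not need any relations among the $g_i$. Let $\Gamma$ be the free group they generate, and let $\sgn$ be the character $g_i\mapsto-1$. We say that a direct sum of finite dimensional $\Gamma$-modules is \emph{sign-free} if $\sgn$ is not a composition factor. This property passes to subquotients and extensions.

\subsection{Exchanging Strands in a Cable}
Fix a closed braid with a distinguished component $K$. Replace $K$ by $N$ blackboard parallel copies, and mark a box on this cable. Let $\HH(Z)$ denote the homology obtained by inserting $Z$ in the box. For $V\in\SBim_N$, let $G(V)$ be the homology obtained by inserting $V$ and setting $y=0$.

By (S4), a bimodule can be slid once around $K$. This gives the isomorphisms required in (A2), so $G$ extends to $\mathcal P_N$. If $\lambda$ has at least three rows, then a shift of $P_\lambda$ is a summand of $\Tr(B_{s_1s_2s_1})$ by (A1). Hence
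\begin{equation}\label{eq:threerows}
G(P_\lambda)=0\quad\text{whenever $\lambda$ has at least three rows.}
\end{equation}

\begin{proposition}\label{prop:ss}
The group $\Gamma$ acts on $\HH(Z)$ for $Z=\Omega,R,C$, and the long exact sequence relating these groups is equivariant. The action commutes with the dots on the other components, and it exchanges the dots on the cable. There is an equivariant spectral sequence converging to $\HH(Z)$ whose second page is
\[
H_*\big(G(\Tr Z)\big)\otimes\Q[y'],
\]
where $y'$ denotes the variables of the other components.
\end{proposition}

\begin{proof}
Define $g_i$ by \eqref{eq:g}, with the middle isomorphism replaced by a slide of $F_i$ once around $K$. To move $F_i=[B_i\{-1\}\to R]$ through a cabled crossing at $y=0$, use the equivalences of (S4) on its two terms, together with a homotopy for the naturality square. This is a homotopy equivalence between Rouquier complexes of the same braid, so it lifts to the $y$-ifications. The slide takes place outside the box and does not depend on $Z$. The long exact sequence is therefore equivariant. The statement about dots holds because dots slide along strands up to homotopy.

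Filter the complex by the homological degree inside the box, plus twice the total degree in all the variables $y$. While $F_i$ is being slid, count its homological degree as well. The filtration is finite in each bidegree. The ordinary differential outside the box preserves the filtration degree. The full differential of $Z$ raises it by one, and the $y$-terms outside the box raise it by two. The first page is thus the complex $G(\Tr Z)\otimes\Q[y']$.

In each step of the slide, the equivalences from (S4) preserve the filtration degree, and the homotopy raises it by one. A correction term involving the $y$'s raises it by at least $2-1=1$, since $F_i$ occupies only two degrees. So $g_i$ is filtered. On the first page, the slide induces the isomorphism $G(VW)\cong G(WV)$, and therefore $g_i$ induces $G$ of the map \eqref{eq:g}.
\end{proof}

The group $S_N$ permutes orientations by permuting the strands of the cable. For an orientation $o$, let
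\[
\Delta_o=\prod(y_i-y_j),
\]
where the product runs over the pairs $i<j$ of strands of the cable which are parallel for $o$.

\begin{lemma}\label{lem:leeaction}
The action of $\Gamma$ on $u^{-1}\HH(R)$ factors through $S_N$. It permutes the summands $M_o$, and the stabilizer of $o$ fixes the generators of $M_o$. The map $\mu$ is injective on $u^{-1}\HH(\Omega)$, and it carries $M_o$ onto $\Delta_oM_o$. Consequently, $u^{-1}\HH(C)$ is sign-free.
\end{lemma}

\begin{proof}
The operator $g_i$ exchanges dots, so it carries generators of $M_o$ to generators of $M_{s_io}$. It is therefore determined by its action at $y=0$. There the filtration in Proposition \ref{prop:ss} has a single step, and $g_i=G(s_i)$. This gives the action of $S_N$.

Suppose strands $i$ and $i+1$ are parallel for $o$. Then $s_i$ acts on a generator of $M_o$ by $\pm1$, and $x_i+x_{i+1}$ acts by $\pm2u$. But $x_i+x_{i+1}$ vanishes on $G(B_i)$. By (A1), it therefore vanishes on the $(-1)$-eigenspace of $G(s_i)$. So $s_i$ fixes the generator. Every stabilizer is conjugate to one generated by such $s_i$, which proves the claim about stabilizers.

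The statement about $\mu$ follows from Lemma \ref{lem:lee}. It gives $u^{-1}\HH(C)=\bigoplus_oM_o/\Delta_oM_o$. A polynomial which is antisymmetric under the stabilizer of $o$ is divisible by $\Delta_o$. By Frobenius reciprocity, this sum is sign-free.
\end{proof}

\section{The Annular Complex of the Full Twist}\label{sec:levels}

In this short section, we set $y=0$ and bound the levels in which the full twist has annular homology.

\begin{proposition}\label{prop:levels}
For $\lambda=(N-j,j)$, the homology of $\Tr(\Omega)_\lambda$ at $y=0$ lies in levels between $-2j$ and $0$.
\end{proposition}

\begin{proof}
We begin with the lower bound. By (S3), $\Omega$ is equivalent to a complex whose terms are products $B_zB_{z'}$, placed in level zero. The Hecke module for $\lambda$ is the Temperley--Lieb module spanned by half-diagrams with $j$ caps. The Kazhdan--Lusztig element $[B_z]$ acts on it as zero or as a single Temperley--Lieb diagram \cite{FG}. Its matrix entries are therefore $0$ or $(q+q^{-1})^k$ with $k\leq j$. So the character of $[B_zB_{z'}]$ involves no power of $q$ below $-2j$, and (A1) gives the lower bound.

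For the upper bound, we show that the homology of $\Tr(\beta)_\lambda$ lies in levels at most zero for every word $\beta$ in the $F_i$. We use induction on the length. By \eqref{eq:cone}, $F_i$ is an iterated cone of $E_i$ in level $0$ and two copies of $R$ in levels $0$ and $-1$. Hence $F_iF_i$ is an iterated cone of $R$ in level $0$ and two copies of $F_i$ in levels $0$ and $-1$. The claim thus follows by induction for any word containing a square.

Braid relations and cyclic shifts do not change $\Tr(\beta)$. By a theorem of Geck and Pfeiffer \cite{GP}, these moves turn any word into one which either contains a square or is a reduced word for an element of minimal length in its conjugacy class. In $S_N$, an element of the latter kind is a product of distinct generators. After further cyclic shifts and commutations, it is an external product of words $F_1\cdots F_{n-1}$. For these, the claim follows from (A3).
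\end{proof}

\section{The Cone of $\mu$ is Sign-Free}\label{sec:annular}

In this section, we prove the main technical result.

Let $\Lambda=\Q[y_1,\dots,y_N]^{S_N}$. The $g_i$ are $\Lambda$-linear chain endomorphisms of $\Tr(C)$ of bidegree $(0,0)$, so they generate a finite dimensional algebra. Choose an idempotent $e$ in this algebra which acts by $1$ on the module $\sgn$, if that module occurs, and by $0$ on every other simple module. Put
\[
Y=e\cdot\Tr(C).
\]
This is a direct summand of $\Tr(C)$. For any additive functor $\Phi$ considered below, the homology of $\Phi(\Tr C)$ is sign-free if and only if $\Phi(Y)$ is acyclic.

\begin{theorem}\label{thm:annular}
The complex $Y_\lambda$ is acyclic for every partition $\lambda$ of $N$ with at most two rows. Equivalently, the minimal complex of $Y$ involves only partitions with at least three rows.
\end{theorem}

The proof is by induction on $N$. The case $N=1$ is clear, since $\mu$ is then the identity. Assume that $N\geq2$ and that the theorem holds for fewer strands. Fix $\lambda=(N-j,j)$, and write $M(Z)=H_*(\Tr(Z)_\lambda)$. This is a finitely generated $\Q[y]$-module.

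\begin{lemma}\label{lem:support}
The $\Lambda$-module $H_*(Y_\lambda)$ is supported on the line $y_1=\dots=y_N$.
\end{lemma}

\begin{proof}
Extend scalars to $\mathbb C$. Suppose the support contains the maximal ideal $\mathfrak m\subset\Lambda$ of the orbit of a point $a\in\mathbb C^N$ whose coordinates are not all equal. Choose $a$ in its orbit so that equal coordinates form consecutive blocks. Let $\Gamma'\subset\Gamma$ be generated by those $g_i$ with $a_i=a_{i+1}$.

Since $e$ is nonzero on $M(C)/\mathfrak mM(C)$, this module has $\sgn$ as a composition factor. By the long exact sequence, so does $Q/\mathfrak mQ$, where $Q$ is either the kernel or the cokernel of $\mu\colon M(\Omega)\to M(R)$.

The module $Q/\mathfrak mQ$ is the sum of its localizations at the points of the orbit. It is therefore induced from its localization $U$ at $a$, along the finite index subgroup of $\Gamma$ that stabilizes $a$. In characteristic zero, induction from a finite index subgroup takes finite dimensional simple modules to semisimple ones. Frobenius reciprocity now shows that $\sgn$ is a composition factor of $U$. In particular, this is true of $U$ as a $\Gamma'$-module.

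The map $\nu$ is $\Gamma'$-equivariant, and it is an equivalence near $a$. By Lemma \ref{lem:rankone}, $U$ is thus a quotient of the kernel or cokernel of
\[
\mu'\colon M(\Omega')\to M(R).
\]
Write $\mu'$ as a composite of maps, each of which untwists a single block. The cone of such a map is an external product with one factor $C_n$, where $n<N$. By induction, $e\cdot\Tr(C_n)$ is equivalent to a complex involving only partitions with at least three rows. By the Littlewood--Richardson rule, the same is true of its induction product with any other complex.

Each map in the composite therefore has sign-free kernel and cokernel, as modules over $\Gamma'$. Hence so does $\mu'$, which is a contradiction.
\end{proof}

\begin{lemma}\label{lem:bottom}
If $H_*(Y_\lambda)\neq0$, then $j=\lfloor N/2\rfloor$. In that case the homology lies in level $2-N$ when $N$ is odd, and in levels $1-N$ and $2-N$ when $N$ is even.
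\end{lemma}

\begin{proof}
Suppose first that $j=0$. The functor $\Tr(-)_\lambda$ then annihilates every term containing some $B_i$. So $M(C)=\Q[y]/\prod_{i<k}(y_i-y_k)$, with the permutation action. This is sign-free, and $Y_\lambda$ is acyclic.

Now suppose that $j\geq1$. Passing to the cone raises the levels of $\Omega$ by one, and $\Tr(R)$ lies in level zero. By Proposition \ref{prop:levels}, the homology of $\Tr(C)_\lambda$ at $y=0$ therefore lies in levels between $1-2j$ and $1$. The coinvariant algebra $\Q[y]\otimes_\Lambda\Q$ has a finite filtration by copies of $\Q$ in level zero. So the same bounds hold for the homology of $\Tr(C)_\lambda\otimes_\Lambda\Q$, and for that of its summand $Y_\lambda\otimes_\Lambda\Q$.

The ring $\Lambda$ lies in level zero, and the differential lowers the level by one. Thus $Y_\lambda$, indexed by level, is a bounded complex of finitely generated graded free $\Lambda$-modules. By the preceding bounds, it is homotopy equivalent to a complex of free $\Lambda$-modules
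\[
0\to T_1\to T_0\to\dots\to T_{1-2j}\to0.
\]

Let $k$ be the largest level in which the homology is nonzero. Then $T_1\to\dots\to T_k$ is a free resolution of a module which contains $H_k(Y_\lambda)$. By Lemma \ref{lem:support}, this module has an associated prime of height at least $N-1$. Its projective dimension is therefore at least $N-1$, by the Auslander--Buchsbaum formula. Hence $1-k\geq N-1$.

All of the homology thus lies in levels between $1-2j$ and $2-N$. Since $2j\leq N$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:annular}]
Let $G_0$ be the functor $G$ for the closure of the trivial 1-braid. For this link there are no crossings outside the box, so $\HH(C)=H_*(G_0(\Tr C))$. By Lemma \ref{lem:leeaction}, the complex $u^{-1}G_0(Y)$ is acyclic.

Let $\lambda_0=(\lceil N/2\rceil,\lfloor N/2\rfloor)$. The module $G_0(P_{\lambda_0})$ is a summand of $G_0(\Tr R)$, so it is free over $\Q[u]$. By Lemma \ref{lem:leeaction}, its rank is the multiplicity of $\lambda_0$ in the permutation representation on $\{\pm1\}^N$. This is one if $N$ is even and two if $N$ is odd.

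Replace $Y$ by its minimal complex. By Lemma \ref{lem:bottom} and \eqref{eq:threerows}, only the summands $P_{\lambda_0}$ survive in $G_0(Y)$. Consider a component of the differential between two of these summands, of polynomial degree $d\geq1$ in the $x_i$. The level of its target exceeds that of its source by $2d-1$.

If $N$ is odd, then there is only one level, and no such component exists. If $N$ is even, then $d=1$. In that case $G_0$ sends the component to an endomorphism of $q$-degree $-2$ of a free module of rank one. This endomorphism is defined over $\Q[u^2]$, so it is zero.

Thus $G_0(Y)$ is equivalent to a free $\Q[u]$-module with zero differential. Since it becomes acyclic when $u$ is inverted, that module is zero. So $P_{\lambda_0}$ does not occur either.
\end{proof}

\begin{corollary}\label{cor:signfree}
For every closed braid and every component $K$, the module $\HH(C)$ is sign-free.
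\end{corollary}

\begin{proof}
By Theorem \ref{thm:annular} and \eqref{eq:threerows}, the complex $G(Y)$ is acyclic. So the second page of the spectral sequence in Proposition \ref{prop:ss} is sign-free.
\end{proof}

\section{Lifting the Transverse Class}\label{sec:cables}

In this section, we prove Theorem \ref{thm:cable}. We first treat the twist on a single cable, in the setting of Proposition \ref{prop:ss}. We say that a class \emph{involves} an orientation $o$ if its image in $M_o$ is nonzero.

\begin{proposition}\label{prop:lift}
Let $z\in\HH(R)$ be a homogeneous class whose $o$-component generates $M_o$. Suppose that every orientation involved in $z$ agrees with $o$ on the cable of $K$. Then there is a homogeneous class $z'\in\HH(\Omega)$, of the same level, whose $o$-component is a generator. Moreover, every orientation involved in $z'$ agrees, away from the cable, with one involved in $z$.
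\end{proposition}

\begin{proof}
Let $f=\Delta_oz$, which has the same level as $z$. Consider the action of $\Q[\Gamma]$ on the finite dimensional pieces of $\HH(R)$, $\HH(C)$ and $u^{-1}\HH(R)$ in the bidegree of $f$. Choose an element $e'$ which acts on their direct sum as an idempotent, by $1$ on the composition factors $\sgn$ and by $0$ on all others.

By Corollary \ref{cor:signfree}, the image of $e'f$ in $\HH(C)$ is zero. Hence $e'f=\mu(z')$ for some homogeneous $z'$. Since $\mu$ has level zero, $z'$ has the same level as $z$.

By Lemma \ref{lem:leeaction}, $e'$ acts on $u^{-1}\HH(R)$ as the antisymmetrizer of $S_N$. Suppose $o'$ is involved in $z$, and $wo'=o$ for some $w\in S_N$. Then $o'$ agrees with $o$ both on and away from the cable, so $o'=o$ and $w$ stabilizes $o$. The stabilizer fixes the generator $z_o$ of $M_o$ and acts on $\Delta_o$ by the sign. The $o$-component of $e'f$ is therefore
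\[
\frac{|\operatorname{Stab}(o)|}{N!}\,\Delta_oz_o.
\]
By Lemma \ref{lem:leeaction}, the $o$-component of $z'$ is a generator. The last statement holds because $\mu$ is injective after inverting $u$, and $S_N$ does not change orientations away from the cable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cable}]
Discard the components with $N_a=0$. Present the link $K_1\cup\dots\cup K_m$ as a closed braid. Use Markov stabilizations of either sign to make the blackboard framing of each $K_a$ equal to $tb(K_a)$. Let $L^+$ be the blackboard cable, with the orientation $o$ specified by $L$.

The link $L^+$ is represented by a union of Legendrian pushoffs of the $K_a$. By Gompf's formula for the first Chern class \cite{Go}, this Legendrian link has
\[
tb=\alpha^2+\sum_a\alpha_a^2,\qquad r=\langle c_1(X),\alpha\rangle.
\]
Lemma \ref{lem:benn} gives a class in $\HH(L^+)$ with $(h_o,q_o)=(0,tb+|r|)$ which involves only $o$.

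Apply Proposition \ref{prop:lift} to the cables of $K_1,\dots,K_m$ in turn. At each stage, the orientations involved agree with $o$ on the cables not yet twisted, so the hypothesis continues to hold. After all the twists have been inserted, the link is $L$. We obtain a class $z\in\HH(L)$, of the original level, whose $o$-component is a generator. In particular, $h_o(z)=0$.

The twist on the $a$th cable changes the writhe by $N_a-\alpha_a^2$. By \eqref{eq:writhe},
\[
q_o(z)=tb+|r|+\sum_a(N_a-\alpha_a^2)=\alpha^2+|\langle c_1(X),\alpha\rangle|+\sum_aN_a.
\]
Setting $y=0$ gives the required class.
\end{proof}

\section{Stein Domains}\label{sec:stein}

In this section, we prove the remaining results of the introduction.

We first remove 1-handles. A Stein domain $X$ is built from a ball using 1-handles and Legendrian 2-handles; see \cite{Go}. For each 1-handle, attach a new Stein 2-handle along a Legendrian knot which runs once over that handle, avoids the others, and is disjoint from the attaching link. These new handles cancel the 1-handles. They leave a ball whose boundary carries a tight, and hence standard, contact structure.

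So $X$ lies in a Stein domain $X'$ of the kind appearing in Theorem \ref{thm:cable}, and $c_1(X')$ restricts to $c_1(X)$. The inclusion induces a map of skein lasagna modules which preserves the empty filling. It therefore suffices to prove both theorems for $X'$, and we assume that $X=X'$.

We use one further standard fact \cite{Ra}. Suppose that every component of an oriented link cobordism meets the incoming end. The induced map on graded Lee homology has degree equal to the Euler characteristic. After inverting $u$, it sends the canonical generator of an orientation to a nonzero multiple of a canonical generator if that orientation extends over the cobordism, and to zero otherwise.

\begin{proof}[Proof of Theorem \ref{thm:adj}]
We may assume that $B$ lies in the 0-handle, and that $S$ meets each 2-handle in parallel copies of the core. Deleting these disks leaves a connected cobordism in $S^3\times I$ between $J$ and a cable $L$ as in Theorem \ref{thm:cable}, with $\alpha=\pm[S]$. Its Euler characteristic is $1-2g-\sum N_a$.

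View this cobordism as running from $L$ to $J$, and apply it to the class from Theorem \ref{thm:cable}. Only the given orientation of $L$ and its reverse extend, and they induce opposite orientations of $J$. The image is therefore not $u$-torsion. Its $q$-degree is
\[
\alpha^2+|\langle c_1(X),\alpha\rangle|+1-2g.
\]
The largest degree of a nontorsion class in the graded Lee homology of $J$ is $s(J)+1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:adj}]
Take $k$ pushoffs of $S$, any two of which meet in $[S]^2$ positive points. Smoothing the intersections gives a connected surface in the class $k[S]$, whose genus $g_k$ satisfies
\[
2g_k-2=k(2g(S)-2)+k(k-1)[S]^2.
\]
Theorem \ref{thm:adj}, with $J$ the unknot, gives $2g_k\geq k^2[S]^2+k|\langle c_1(X),[S]\rangle|$. Cancel $k^2[S]^2$, divide by $k$, and let $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lasagna}]
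For $\mathbf r\in\mathbb N^m$, let $L_{\mathbf r}$ be the cable with $p_a=q_a=r_a$ and alternating orientations. It bounds a union $A$ of $|\mathbf r|=\sum r_a$ annuli, which join adjacent strands. Let
\[
D_{\mathbf r}\colon\Kh(L_{\mathbf r})\to\Q
\]
be the map induced by $A$ with one dot on each annulus.

By \cite{MN,HRW}, the summand of $\mathcal S_0^2(X;\Q)$ in homology class zero is a directed colimit over $\mathbf r$. Its terms are the images, in the dual spaces $\Kh(L_{\mathbf r})^*$, of the Jones--Wenzl projectors formed from undotted annuli. Its maps are induced by dotted annuli, and the empty filling is the element $1$ at $\mathbf r=0$.

Precomposing $D_{\mathbf r}$ with an undotted annulus produces either a dotted torus or a surface with two dots. Both give zero. Hence $D_{\mathbf r}$ is fixed by the projectors, and it represents the empty filling at stage $\mathbf r$, up to a nonzero scalar. It remains to show that $D_{\mathbf r}\neq0$ for every $\mathbf r$.

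Theorem \ref{thm:cable} gives a class $z$ of bidegree $(0,2|\mathbf r|)$ with nonzero component along the given orientation $o$. Choose one boundary circle of each annulus. Multiply $z$ by the product of the operators $\mathsf X\pm u$ on these circles, with signs chosen to select $o$. Then apply the map induced by $A$.

The only orientation which survives both steps is $o$, so the result is a nonzero element of $\Q[u]$. Its degree is $2|\mathbf r|-2|\mathbf r|+\chi(A)=0$, so it is a nonzero constant. Setting $u=0$ shows that this constant is the value of $D_{\mathbf r}$ on the image of $z$ in $\Kh(L_{\mathbf r})$. This completes the proof of Theorem \ref{thm:lasagna}.
\end{proof}

\end{document}
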